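\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\w}{\omega}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\Hb}{\overline H}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\noindent{\large\bf Convexity of directional entropy and Shannon-McMillan theorems\\
for cellular automata along convex surfaces}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract:}
Milnor asked whether the measure-theoretic directional entropy of a cellular automaton depends continuously on the direction. Park showed that it does for automata on the line. We answer the question in every dimension, and in a stronger form: the entropy along a hyperplane is a seminorm of the normal vector. This holds for every invariant measure of every $\Z^d$-action on a compact metric space with an expansive half-space. The seminorm is the width function of a convex set, the entropy body. Milnor's entropy of any convex region of space-time is a mixed volume with this body, and we prove a corresponding Shannon-McMillan-Breiman theorem. As an application, entropy is subadditive for commuting automata on the line.

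\section{Introduction}

The space-time diagram of a cellular automaton on $\Z^n$, started from an invariant measure, is a stationary random field on $\Z^d$, $d=n+1$. Its specific entropy vanishes, because every row determines the later rows. The information in a large region grows only like the surface of the region. Milnor \cite{Mil86,Mil88} built a theory of entropy at this order, for automata of any dimension. Its basic quantity is the directional entropy, the information per unit area along a hyperplane, and he asked whether this depends continuously on the direction. For $n=1$ the problem was taken up by Sinai \cite{Sin85} and Park \cite{Par94}, and it was solved by Park \cite{Par99}.

We solve the problem for all $n$ by showing that directional entropy is convex. The method comes from Brettschneider's work \cite{Bre08} on the surface-order entropy of Gibbs measures, which extends that of F\"ollmer and Ort \cite{FoOrt88}. She conditions site by site along the lattice approximation of a planar curve, treats the fractional part of the intercept as an additional uniform variable, and obtains the entropy of the curve as an integral over its tangents. Her theorem for curves requires a strong $0$-$1$ law. This fails for every non-trivial space-time diagram, whose tail field is the full $\sigma$-algebra. We show that for solid convex regions the supporting half-spaces can take its place.

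{\bf Directional entropy.}
For a bounded set $B\subset\R^d$, let $H(B)$ be the entropy of the field on $B\cap\Z^d$. Let $U_r$ be the closed Euclidean ball of radius $r$ about the origin. Milnor's {\it $n$-dimensional entropy} of a compact set $K$ is
\begin{equation}\label{Milnor}
\cH(K):=\sup_{w\ge0}\ \limsup_{t\to\infty}\ t^{-n}H(tK+U_w).
\end{equation}
The {\it directional entropy} of a vector $\nu\ne0$ is $h(\nu):=|\nu|\,\cH(D)$, where $D$ is a unit cube in the hyperplane $\nu^\perp$, and $h(0):=0$. If $d=2$ and $\nu$ is $v\in\Z^2$ rotated by a right angle, then $h(\nu)$ is the Kolmogorov-Sinai entropy of the shift by $v$.

Milnor proved continuity in the space-like directions, where a hyperplane determines its future. Boyle and Lind \cite{BL97} carried the theory over to actions on compact metric spaces and proved continuity on the open set of expansive directions. The difficulty lies in the remaining directions. There Park's theorem gives continuity for automata on the line. For commuting $C^2$ diffeomorphisms, Hu \cite{Hu93} proved subadditivity of entropy by means of smooth ergodic theory. For automata we know of no earlier proof of continuity in all directions when $n\ge2$, nor of convexity when $n=1$.

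{\bf The entropy body.}
Order $\Z^d$ lexicographically, with time as the leading coordinate. We define the {\it entropy flux} through a hyperplane with outer normal $\nu$ by
\[
s(\nu):=\int_0^\infty H\big(\w(0)\,\big|\,\w(z):\ z\prec0,\ z\cdot\nu\le a\big)\,da .
\]
We prove that $s$ is the support function of a compact convex set $E$ (Theorem \ref{Convex}). We then show that, for every compact convex $K$ with area measure $S_K$,
\begin{equation}\label{Main}
\cH(K)=\int s\,dS_K,\qquad\mbox{and in particular}\qquad h(\nu)=s(\nu)+s(-\nu)
\end{equation}
(Theorem \ref{Sets} and Corollary \ref{Seminorm}). Thus $h$ is the width function of $E$. It is a seminorm, and therefore Lipschitz continuous. For an ergodic field and a set $K$ with interior points, the rescaled information in $tK$ converges almost surely (Theorem \ref{SMB}).

All of this holds whenever the error in predicting a site from its recent past is integrable (Definition \ref{Pred}). The condition is satisfied by every cellular automaton (Theorem \ref{CA}), and by a suitable generator of every action with an expansive half-space (Theorem \ref{Exp}). We also compute the rescaled entropy of higher-dimensional automata studied in \cite{BT12,Bur21} (Corollary \ref{Rate}), and we prove Hu's inequality for commuting automata on the line (Theorem \ref{Comm}). For linear automata, $E$ is a multiple of the Newton polytope.

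The results concern measure-theoretic entropy. The topological directional entropy of an automaton can be discontinuous \cite{Smi88}. They also concern hyperplanes. We do not settle the continuity of $k$-dimensional entropy for actions with an expansive $k$-plane when $k<d-1$.

{\bf About the proofs.}
There are three steps.

{\it (i) Hyperplanes:}
After averaging over a uniform translation of the lattice, the chain rule writes the entropy of a region as an integral of conditional entropies. A slab lies in the half-space bounded by either of its faces. Its entropy per unit area is therefore at least the sum of the two fluxes, up to a term that vanishes as its thickness grows. For $n=1$, a splitting into two sides, averaged over the intercept, is already present in \cite{Sin85}.

{\it (ii) Polytopes:}
Sites deep inside a polytope are predictable from their past. Sites near a facet see a half-space. This gives \eqref{Main} for polytopes.

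{\it (iii) Convex sets:}
A prism carries at least as much entropy as one of its faces. By (i) and (ii), this is the triangle inequality for $s$. The passage from monotonicity to convexity is familiar from the theory of valuations \cite{McM90}. Once $s$ is known to be continuous, general convex sets can be approximated by polytopes.

{\bf Outline of the paper.}
Section \ref{rf} fixes the notation. Section \ref{hyp} introduces the flux, and Section \ref{gs} proves \eqref{Main}. Section \ref{smb} contains the Shannon-McMillan theorem. Section \ref{ca} applies the results to automata and expansive actions and gives two examples.

\section{Random fields}\label{rf}

Let $d\ge2$ and $n=d-1$, and let $\Upsilon$ be a finite set. Let $P$ be a probability measure on $\Upsilon^{\Z^d}$ which is invariant under the shifts $\theta_v\w(u)=\w(u+v)$. We write $\mathbb E$ for its expectation. For bounded $B\subset\R^d$ put
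\[
\I(B):=-\log P[\w_{B\cap\Z^d}],\qquad H(B):=\mathbb E\,\I(B).
\]
Both increase with $B$. The $n$-dimensional volume of a subset $G$ of a hyperplane is denoted by $|G|$.

Fix a translation-invariant total order $\prec$ on $\Z^d$. For any $B\subset\R^d$, let $\mathcal P_B$ be the $\sigma$-algebra generated by the $\w(z)$ with $z\in B\cap\Z^d$ and $z\prec0$. Define
\[
\J(B):=-\log P[\w(0)\,|\,\mathcal P_B],\qquad g(B):=\mathbb E\,\J(B).
\]
The function $g$ decreases as $B$ increases, and $0\le g\le\log|\Upsilon|$. By martingale convergence,
\begin{equation}\label{mart}
g(B\cap U_r)\downarrow g(B)\qquad(r\to\infty).
\end{equation}
For unbounded $B$ we use the version $\J(B)=\limsup_{r\in\mathbb N}\J(B\cap U_r)$. It is jointly measurable in $\w$ and in the parameters of the sets occurring below. Conditioning on the sites of a bounded set $B$ in increasing order gives
\begin{equation}\label{chain}
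\I(B)=\sum_{z\in B\cap\Z^d}\J(B-z)\circ\theta_z .
\end{equation}

\begin{definition}\label{Pred}
Let $\delta(r):=g(U_r)$. The field $P$ is {\rm predictable} if, for some choice of the order,
\[
\Delta:=\int_0^\infty\delta(r)\,dr<\infty .
\]
\end{definition}

Throughout Sections \ref{hyp}--\ref{smb}, $P$ is predictable and $\prec$ is such an order. The next lemma is a form of the sandwich argument of Algoet and Cover \cite{AC88}. It is needed only in Section \ref{smb}.

\begin{lemma}\label{Sandwich}
Let $B\subset\R^d$, let $A\subset B\cap\Z^d$ be finite, and let $C_z\subset B-z$ for $z\in A$. Then
\[
\mathbb E\exp\Big(\sum_{z\in A}\big(\J(B-z)-\J(C_z)\big)\circ\theta_z\Big)\le1 .
\]
\end{lemma}

\begin{proof}
Write $A=\{z_1\prec\dots\prec z_m\}$, and let $\mathcal G_j$ be generated by the sites of $B$ which precede $z_j$. The exponential is the product of the ratios $p_j'(\w(z_j))/p_j(\w(z_j))$. Here $p_j$ is the conditional law of $\w(z_j)$ given $\mathcal G_j$, and $p'_j$ is its conditional law given a smaller $\sigma$-algebra. The first $j-1$ ratios are $\mathcal G_j$-measurable. The conditional expectation of the $j$th ratio given $\mathcal G_j$ is at most $\sum_{y\in\Upsilon}p'_j(y)=1$. Integrate out the ratios in decreasing order of $j$.
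\end{proof}

\section{The entropy along hyperplanes}\label{hyp}

The lattice points of a region depend on its position relative to $\Z^d$. Following \cite{Bre08}, we make this position uniformly distributed. For a compact convex set $B$ put
\[
\Hb(B):=\int_{[0,1)^d}H(B+y)\,dy .
\]
This quantity increases with $B$.

\begin{lemma}\label{Average}
We have $\Hb(B)=\int_B g(B-x)\,dx$. In particular, $\Hb$ is invariant under all translations of $\R^d$.
\end{lemma}

\begin{proof}
By \eqref{chain}, $H(B+y)=\sum_{z\in\Z^d}1_B(z-y)\,g(B-(z-y))$. As $z$ ranges over $\Z^d$ and $y$ over $[0,1)^d$, the point $x=z-y$ covers $\R^d$ exactly once.
\end{proof}

\begin{definition}
Let $\Pi(\nu,a):=\{z\in\R^d: z\cdot\nu\le a\}$. The {\rm entropy flux} is
\[
s(\nu):=\int_0^\infty g\big(\Pi(\nu,a)\big)\,da\quad(\nu\ne0),\qquad s(0):=0 .
\]
\end{definition}

A change of variables gives $s(c\nu)=c\,s(\nu)$ for $c>0$. If $|\nu|=1$ then $\Pi(\nu,a)\supset U_a$, and therefore
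\begin{equation}\label{bound}
g\big(\Pi(\nu,a)\big)\le\delta(a),\qquad 0\le s(\nu)\le\Delta .
\end{equation}

\begin{lemma}\label{Slab}
Let $D$ be a compact convex subset of a hyperplane with unit normal $\nu$. For every $w>0$,
\[
\Hb\big(D+[-w,w]\nu\big)\ \ge\ |D|\int_0^w\Big(g\big(\Pi(\nu,a)\big)+g\big(\Pi(-\nu,a)\big)\Big)\,da .
\]
\end{lemma}

\begin{proof}
Let $B=D+[-w,w]\nu$. One half of $B$ consists of the points $x=\xi+(w-a)\nu$ with $\xi\in D$ and $0\le a\le w$. For such a point, $B-x\subset\Pi(\nu,a)$, so that $g(B-x)\ge g(\Pi(\nu,a))$. The other half is treated in the same way with $-\nu$. Now apply Lemma \ref{Average}.
\end{proof}

\section{The entropy of general shapes}\label{gs}

\subsection{Polytopes}

In what follows, a polytope is convex and has interior points. Let $L$ be a polytope with facets $G_1,\dots,G_m$ and outer unit normals $\nu_1,\dots,\nu_m$. Put
\[
\cS(L):=\sum_{k=1}^m|G_k|\,s(\nu_k).
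\]
For $x\in tL$, let $a(x)$ be the distance from $x$ to the boundary of $tL$. The ball $x+U_{a(x)}$ lies in $tL$, and for almost every $x$ it touches exactly one facet. Hence almost every $x\in tL$ has a unique representation
\begin{equation}\label{coord}
x=t\xi-a\nu_k,\qquad \xi\in G_k,\quad a>0,\quad x+U_a\subset tL .
\end{equation}
In these coordinates $a=a(x)$ and $dx=t^n\,d\xi\,da$.

\begin{thm}\label{Poly}
For every polytope $L$, $\ t^{-n}\,\Hb(tL)\to\cS(L)$ as $t\to\infty$.
\end{thm}

\begin{proof}
By Lemma \ref{Average} and \eqref{coord},
\[
t^{-n}\,\Hb(tL)=\sum_{k=1}^m\int_{G_k}\int_0^\infty 1_{\{x+U_a\subset tL\}}\;g(tL-x)\,da\,d\xi,
\qquad x=t\xi-a\nu_k .
\]
The integrand is at most $\delta(a)$, which is integrable. Fix $a$ and a point $\xi$ in the relative interior of $G_k$. The distance from $x$ to the hyperplanes of the other facets of $tL$ tends to infinity. So for every $r\ge a$ and all large $t$,
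\[
\Pi(\nu_k,a)\cap U_r\ \subset\ tL-x\ \subset\ \Pi(\nu_k,a).
\]
By \eqref{mart}, the integrand converges to $g(\Pi(\nu_k,a))$. Dominated convergence completes the proof.
\end{proof}

\subsection{Convexity}

\begin{thm}\label{Convex}
For all $\nu_1,\nu_2\in\R^d$, $\ s(\nu_1+\nu_2)\le s(\nu_1)+s(\nu_2)$.
\end{thm}

\begin{proof}
We first compare a polytope $L$ with one of its facets $D$, whose unit normal we call $e$. Suppose that $L\supset x_0+U_\varrho$ with $\varrho>0$. Then
\[
tD+[-w,w]e\ \subset\ tL+U_w\ \subset\ (t+w/\varrho)L-(w/\varrho)x_0 .
\]
Apply $\Hb$, divide by $t^n$, and use Lemma \ref{Slab} and Theorem \ref{Poly}. Letting $t\to\infty$ and then $w\to\infty$ gives
\begin{equation}\label{facet}
|D|\,\big(s(e)+s(-e)\big)\le\cS(L).
\end{equation}

If $\nu_1$ and $\nu_2$ are linearly dependent, the theorem follows from homogeneity and $s\ge0$. Otherwise put $\nu=\nu_1+\nu_2$. In the plane spanned by $\nu_1$ and $\nu_2$ there is a triangle whose edges have outer normals $\nu_1,\nu_2,-\nu$ and lengths $|\nu_1|,|\nu_2|,|\nu|$. Let $L$ be its product with a cube of side $M$ in the orthogonal complement. If $d=2$, then $L$ is the triangle itself. Let $D$ be the facet of $L$ with normal $-\nu$.

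Apart from the three facets which come from the edges of the triangle, the facets of $L$ have total area $O(M^{d-3})$. By \eqref{bound}, \eqref{facet} and homogeneity,
\[
M^{d-2}\big(s(\nu)+s(-\nu)\big)\le M^{d-2}\big(s(\nu_1)+s(\nu_2)+s(-\nu)\big)+O(M^{d-3}).
\]
Divide by $M^{d-2}$, let $M\to\infty$, and cancel the finite term $s(-\nu)$.
\end{proof}

A finite sublinear function is the support function of a compact convex set. This allows the following definition.

\begin{definition}
The {\rm entropy body} of $P$ is the compact convex set $E\subset\R^d$ with $s(\nu)=\max_{z\in E}z\cdot\nu$ for all $\nu$.
\end{definition}

\subsection{Convex sets}

We recall three facts about the area measure $S_K$ of a non-empty compact convex set $K$; cf.~\cite[Sections 4.2 and 5.1]{Sch14}. It is a measure on the unit sphere which depends weakly continuously on $K$ in the Hausdorff metric. For a polytope it gives mass $|G_k|$ to each $\nu_k$. If $K$ lies in a hyperplane with unit normal $\nu$, it gives mass $|K|$ to each of $\nu$ and $-\nu$. Since $s$ is continuous,
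\[
\cS(K):=\int s\,dS_K
\]
is a continuous extension of $\cS$ to all such $K$. It is $d$ times the mixed volume $V(K,\dots,K,E)$.

\begin{thm}\label{Sets}
Let $K$ be a non-empty compact convex set. Then $\cH(K)=\cS(K)$, and the $\limsup$ in \eqref{Milnor} may be replaced by $\liminf$. Moreover,
\begin{equation}\label{limit}
t^{-n}H(tK+U_w)\longrightarrow\cS(K)
\end{equation}
holds for every $w\ge0$ if $K$ has interior points. If $\delta(r_0)=0$, it holds for every $K$ and every $w\ge r_0+\sqrt d$.
\end{thm}

\begin{proof}
Let $L$ be a polytope which contains $K$ in its interior. For large $t$ we have $tK+U_w\subset tL+y$ for all $y\in[0,1)^d$. Hence $H(tK+U_w)\le\Hb(tL)$. Applying Theorem \ref{Poly} and letting $L\to K$, we obtain
\[
\limsup_{t\to\infty}t^{-n}H(tK+U_w)\le\cS(K)\qquad\mbox{for every }w .
\]

If $K$ has interior points, let $L$ be a polytope in its interior. Then $H(tK)\ge\Hb(tL)$ for large $t$, and letting $L\to K$ gives \eqref{limit}.

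Otherwise $K$ lies in a hyperplane, with unit normal $\nu$ say. For all $y\in[0,1)^d$ we have $tK+[-w,w]\nu+y\subset tK+U_{w+\sqrt d}$. By Lemma \ref{Slab},
\[
t^{-n}H\big(tK+U_{w+\sqrt d}\big)\ge|K|\int_0^w\Big(g\big(\Pi(\nu,a)\big)+g\big(\Pi(-\nu,a)\big)\Big)\,da
\]
for every $t$. The right-hand side increases to $\cS(K)$ as $w\to\infty$. If $\delta(r_0)=0$, then by \eqref{bound} it equals $\cS(K)$ for all $w\ge r_0$.
\end{proof}

\begin{cor}\label{Seminorm}
The directional entropy of a predictable field is the seminorm
\[
h(\nu)=s(\nu)+s(-\nu).
\]
In particular, $|h(\nu)-h(\nu')|\le2\Delta\,|\nu-\nu'|$, and the zeros of $h$ form a linear subspace.
\end{cor}

\begin{proof}
Apply Theorem \ref{Sets} to a unit cube in $\nu^\perp$, and use Theorem \ref{Convex} and \eqref{bound}.
\end{proof}

\section{A Shannon-McMillan theorem along convex surfaces}\label{smb}

In this section $P$ is also ergodic under the full group $\Z^d$. We do not assume ergodicity along any hyperplane. Instead we average over translations of order $t$, which turns sums over a surface into sums over a volume.

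We use the pointwise ergodic theorem in the following form. If $f$ is integrable and $\psi$ is continuous with compact support, then
\begin{equation}\label{erg}
t^{-d}\sum_{z\in\Z^d}\psi(z/t)\,f\circ\theta_z\longrightarrow\mathbb Ef\int\psi\qquad P\mbox{-almost surely.}
\end{equation}
For indicators of boxes with a corner at the origin this is the multiparameter ergodic theorem \cite[Section 6.2]{Kre85}. It extends to all boxes by inclusion-exclusion, and to continuous $\psi$ by uniform approximation.

Fix a polytope $L$, numbers $\varepsilon,\ell>0$, and compact subsets $G_k'$ of the relative interiors of the facets $G_k$. Call $x$ {\it $k$-regular} if $x=t\xi-a\nu_k$ with $\xi\in G_k'$ and $0\le a\le\ell$. If $t$ is large, such a point lies in $tL$ and determines $k$, and
\begin{equation}\label{regular}
a=a(x),\qquad (tL-x)\cap U_\ell=\Pi(\nu_k,a)\cap U_\ell .
\end{equation}
Let $\chi$ be a continuous probability density supported in $U_\varepsilon$. Write $B_y:=tL+y$, and let $\langle\,\cdot\,\rangle$ denote the average over $y$ with density $t^{-d}\chi(y/t)$. Let $A_k(y)$ be the set of sites $z$ for which $z-y$ is $k$-regular.

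\begin{lemma}\label{Layer}
Let $(f_a)_{0\le a\le\ell}$ be a jointly measurable family of non-negative random variables with $\int_0^\ell\mathbb Ef_a\,da<\infty$. Then, almost surely,
\[
t^{-n}\Big\langle\sum_{z\in A_k(y)}f_{a(z-y)}\circ\theta_z\Big\rangle\longrightarrow|G_k'|\int_0^\ell\mathbb Ef_a\,da .
\]
\end{lemma}

\begin{proof}
Substituting $y=z-t\xi+a\nu_k$, the left-hand side becomes
\[
t^{-d}\sum_{z\in\Z^d}\int_0^\ell\int_{G_k'}\chi\Big(\frac zt-\xi+\frac{a\nu_k}t\Big)\,d\xi\ f_a\circ\theta_z\,da .
\]
Put $f=\int_0^\ell f_a\,da$. Only sites with $|z|=O(t)$ contribute, and $\chi$ is uniformly continuous. By \eqref{erg}, the term $a\nu_k/t$ can therefore be dropped with an error which tends to $0$ almost surely. What remains is the average in \eqref{erg} with $\psi(u)=\int_{G_k'}\chi(u-\xi)\,d\xi$, and $\int\psi=|G'_k|$.
\end{proof}

\begin{thm}\label{SMB}
Let $P$ be predictable and ergodic, and let $K$ be a compact convex set with interior points. Then
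\[
t^{-n}\,\I(tK)\longrightarrow\cS(K)\qquad P\mbox{-almost surely and in }L^1(P).
\]
\end{thm}

\begin{proof}
From now on $t$ is an integer, and $\tau$ denotes any real number in $[t-1,t]$. Suppose that $X_{t,y}$ is one of the sums in Lemma \ref{Sandwich}. By Jensen's inequality, $\mathbb E\exp\langle X_{t,y}\rangle\le1$. Markov's inequality and the Borel-Cantelli lemma then show that, almost surely,
\begin{equation}\label{BC}
\langle X_{t,y}\rangle\le2\log t\qquad\mbox{for all large }t .
\end{equation}

{\it Lower bound.}
Choose $L$ and $\varepsilon$ with $L+U_{2\varepsilon}\subset K$. For large $t$ and $|y|\le\varepsilon t$ we have $B_y\subset\tau K$. The terms in \eqref{chain} are non-negative, so
\[
\I(\tau K)\ge\langle\I(B_y)\rangle\ge\sum_{k=1}^m\Big\langle\sum_{z\in A_k(y)}\J(B_y-z)\circ\theta_z\Big\rangle .
\]
For each $k$, apply Lemma \ref{Sandwich} with $A=A_k(y)$ and $C_z=B_y-z$, taking for $B$ the half-space which supports $B_y$ along its $k$th facet. Then $B-z=\Pi(\nu_k,a(z-y))$. By \eqref{BC}, we may replace $\J(B_y-z)$ by $\J(\Pi(\nu_k,a(z-y)))$ at a total cost of at most $2m\log t$. Lemma \ref{Layer} now gives, almost surely,
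\[
\liminf_{\tau\to\infty}\tau^{-n}\I(\tau K)\ge\sum_{k=1}^m|G_k'|\int_0^\ell g\big(\Pi(\nu_k,a)\big)\,da .
\]
Along sequences, let $\ell\to\infty$ and $|G_k\setminus G_k'|\to0$, and then $L\to K$.

{\it Upper bound.}
Choose $L$ and $\varepsilon$ with $K+U_{2\varepsilon}\subset L$, so that $\tau K\subset B_y$ for large $t$ and $|y|\le\varepsilon t$. For a site $z$ of $B_y$ put $a=a(z-y)$. Let $C_z=\Pi(\nu_k,a)\cap U_\ell$ if $z\in A_k(y)$, and $C_z=U_a$ if $z$ belongs to none of the sets $A_k(y)$. In both cases $C_z\subset B_y-z$, in the first by \eqref{regular}. By \eqref{chain}, Lemma \ref{Sandwich} with $B=B_y$, and \eqref{BC},
\[
\I(\tau K)\le\Big\langle\sum_{z\in B_y\cap\Z^d}\J(C_z)\circ\theta_z\Big\rangle+2\log t
\]
for all large $t$.

Lemma \ref{Layer} applies to the sites in the sets $A_k(y)$. For the other sites we use the coordinates \eqref{coord}. Their contribution, divided by $t^n$, is at most $\|\chi\|_\infty\,t^{-d}\sum_{|z|\le Rt}\Psi\circ\theta_z$. Here $R$ depends only on $L$ and $\varepsilon$, and
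\[
\Psi:=\sum_{k=1}^m\Big(|G_k|\int_\ell^\infty\J(U_a)\,da+|G_k\setminus G_k'|\int_0^\ell\J(U_a)\,da\Big).
\]
By \eqref{erg}, almost surely,
\[
\limsup_{\tau\to\infty}\tau^{-n}\I(\tau K)\le\sum_{k=1}^m|G_k|\int_0^\ell g\big(\Pi(\nu_k,a)\cap U_\ell\big)\,da+C\,\mathbb E\Psi ,
\]
where $C$ depends only on $L$, $\varepsilon$ and $\chi$. Let $\ell\to\infty$ and $|G_k\setminus G_k'|\to0$. Then $\mathbb E\Psi\to0$, because $\Delta<\infty$. The integrands are bounded by $\delta(a)$, so by \eqref{mart} the sum tends to $\cS(L)$. Finally let $L\to K$.

This proves almost sure convergence. The variables are non-negative, and their means converge by Theorem \ref{Sets}. Convergence in $L^1(P)$ follows from Scheff\'e's lemma.
\end{proof}

\section{Cellular automata and expansive actions}\label{ca}

\subsection{Milnor's problem}

A {\it cellular automaton} of radius $\rho\in\mathbb N$ is a map $F$ of $\Upsilon^{\Z^n}$ which commutes with the shifts and for which $(F\eta)(0)$ depends only on the values of $\eta$ in $[-\rho,\rho]^n$. Let $\mu$ be a probability measure which is invariant under $F$ and under the shifts, and let $h_0$ be its specific entropy. The {\it space-time field} is the stationary field $P$ on $\Z^n\times\Z$ in which every row has law $\mu$ and is the image under $F$ of the preceding row. We use the lexicographic order with the last coordinate leading, and put $Q:=[-\rho,\rho]^n\times\{-1\}$.

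\begin{thm}\label{CA}
For every $n\ge1$, every cellular automaton on $\Z^n$ and every such $\mu$, the space-time field is predictable and its directional entropy is a seminorm. The entropy body lies in $h_0\operatorname{conv}(\{0\}\cup Q)$. In particular, for all $\nu,\nu'$ with $\nu-\nu'=(\xi,u)\in\R^n\times\R$,
\[
|h(\nu)-h(\nu')|\le h_0\,\big(2\rho\,\|\xi\|_1+|u|\big).
\]
\end{thm}

\begin{proof}
The value $\w(0)$ is a function of the sites in $Q$, all of which precede $0$. So $g(B)=0$ whenever $B\supset Q$. Hence $\delta(r)=0$ for large $r$, and Corollary \ref{Seminorm} applies.

If $z\cdot\nu\le0$ for all $z\in Q$, then $\Pi(\nu,a)\supset Q$ for every $a\ge0$, so $s(\nu)=0$. By the bipolar theorem, $E$ lies in the cone spanned by $Q$.

Next, $g(\Pi(-e_d,a))=0$ for $a\ge1$. For $0\le a<1$ it is the entropy of a site given the earlier sites of its own row, which is $h_0$. Thus $s(-e_d)=h_0$, and $E\subset\{z_d\ge-h_0\}$. This proves the inclusion. The last claim follows from $|h(\nu)-h(\nu')|\le h(\nu-\nu')$, since $h$ is the width function of $E$.
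\end{proof}

For $n\ge2$, the Kolmogorov-Sinai entropy of $F$ is often infinite, and one rescales it by the surface of the observation window \cite{BT12,Bur21}. This quantity is also determined by the flux.

\begin{cor}\label{Rate}
Let $n\ge2$, and let $O\subset\R^n$ be a compact convex set with interior points. Let $\alpha_t$ be the partition of $\Upsilon^{\Z^n}$ by the coordinates in $tO$. Then
\[
t^{1-n}\,h_\mu(F,\alpha_t)\longrightarrow\int s(\xi,0)\,S_O(d\xi).
\]
\end{cor}

\begin{proof}
The entropy $h_\mu(F,\alpha_t)$ is the limit of $H(tO\times[0,T])/T$ as $T\to\infty$, and also the infimum of this ratio over $T>0$. Take $T=Mt$. By Theorem \ref{Sets}, the upper limit is at most
\[
\cS(O\times[0,M])/M=\int s(\xi,0)\,S_O(d\xi)+|O|\,h_0/M ,
\]
and $M$ is arbitrary.

For the lower limit, let $L\subset\R^n$ be a polytope in the interior of $O$. For $x\in tL$, let $\xi(x)$ be the outer unit normal of the nearest facet and $a(x)$ the distance to it. By Lemma \ref{Average}, for large $t$ and all $T$,
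\[
H\big(tO\times[0,T+1]\big)\ge\Hb\big(tL\times[0,T]\big)\ge T\int_{tL}g\big(\Pi((\xi(x),0),a(x))\big)\,dx .
\]
So $h_\mu(F,\alpha_t)$ is at least the last integral. In the coordinates \eqref{coord} for $\R^n$, dominated convergence shows that this integral, divided by $t^{n-1}$, tends to $\int s(\xi,0)\,S_L(d\xi)$. Now let $L\to O$.
\end{proof}

\subsection{Expansive actions}

Let $(T^z)_{z\in\Z^d}$ be an action by homeomorphisms of a compact metric space $X$, and let $\mu$ be an invariant Borel probability measure. A finite Borel partition $\alpha$ defines a random field, namely the names $\w(z)=\alpha(T^zx)$. The directional entropy $h_\mu(\nu)$ of the action is the supremum over $\alpha$ of the directional entropies of these fields.

We say that $x$ and $y$ are {\it $\varepsilon$-close on} $A\subset\Z^d$ if $\dist(T^zx,T^zy)\le\varepsilon$ for all $z\in A$. The action has an {\it expansive half-space} if there are $\lambda\ne0$ and $\varepsilon>0$ such that any two points which are $\varepsilon$-close on $\{z:z\cdot\lambda\le0\}$ coincide. This holds in particular if the action has an expansive hyperplane in the sense of \cite{BL97}.

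\begin{thm}\label{Exp}
If the action has an expansive half-space, then $h_\mu$ is a seminorm on $\R^d$ for every invariant measure $\mu$.
\end{thm}

\begin{proof}
We construct a generator whose field is predictable. The use of the metrization lemma follows Fathi \cite{Fat89}.

The set $\{z\cdot\lambda<0\}$ contains a lattice translate of $\{z\cdot\lambda\le0\}$, so points which are $\varepsilon$-close on it coincide. By compactness, it has a finite non-empty subset $N$ such that $\varepsilon$-closeness on $N$ implies $\dist(x,y)<\varepsilon/3$. Put $N_0=\{0\}$ and $N_{j+1}=N_j+N$. Let $W_j$ be the set of pairs which are $\varepsilon$-close on $N_j$.

The sets $W_j$ are symmetric neighbourhoods of the diagonal. Pairs in $W_{j+1}$ are $\varepsilon/3$-close on $N_j$, so $W_{j+1}\circ W_{j+1}\circ W_{j+1}\subset W_j$. For such a sequence, the metrization lemma \cite[Lemma 6.12]{Kel55} provides a pseudometric $p$ on $X$ with
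\[
\{p<1/4\}\subset W_0\qquad\mbox{and}\qquad W_j\subset\{p<2^{-j-1}\}\quad(j\ge0).
\]
In particular, $p$ is continuous.

Cover $X$ by finitely many open $p$-balls of radius $1/16$, with centres $x_i$. Put
\[
Y_{i,j}(r):=\{x:\ |p(x_i,x)-r|\le2^{-j}\}.
\]
Since $\int\mu(Y_{i,j}(r))\,dr\le2^{1-j}$, the series $\sum_j2^{j/2}\mu(Y_{i,j}(r))$ converges for almost every $r$. Choose such a radius $r_i\in(1/16,1/8)$ for each $i$. Then the set $Y_j:=\bigcup_iY_{i,j}(r_i)$ has measure $O(2^{-j/2})$.

Let $\alpha$ be the partition generated by the balls $\{p(x_i,\cdot)<r_i\}$. Two points in the same atom satisfy $p<1/4$, and hence are at distance at most $\varepsilon$. So the names separate points, and $\alpha$ is a generator.

If $x$ and $y$ have the same name on $N_j$, then $p(x,y)<2^{-j-1}$. If in addition $x\notin Y_j$, they lie in the same atom of $\alpha$. Thus $\w(0)$ can be guessed from $\w_{N_j}$ with error probability $O(2^{-j/2})$. Order $\Z^d$ by the value of $z\cdot\lambda$, breaking ties lexicographically, and let $N\subset U_R$. For $j\ge1$, the set $N_j$ precedes $0$ and lies in $U_{jR}$. Fano's inequality gives $\delta(jR)=O(j\,2^{-j/2})$. So the field of $\alpha$ is predictable.

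It remains to check that $\alpha$ attains the supremum which defines $h_\mu$. Let $\beta$ be a finite partition, and let $\eta>0$. For some $r$, the conditional entropy of $\beta$ given the $\alpha$-name on $U_r$ is less than $\eta$. For a unit cube $D$ in a hyperplane and $t\ge1$, the set $tD+U_w$ has at most $C_wt^n$ sites. Therefore
\[
H_\beta(tD+U_w)\le H_\alpha(tD+U_{w+r})+C_w\,\eta\,t^n .
\]
As $\eta$ is arbitrary, $\cH_\beta(D)\le\cH_\alpha(D)$. Now apply Corollary \ref{Seminorm}.
\end{proof}

For example, let $S$ be an expansive homeomorphism and let $S'$ be any homeomorphism which commutes with it. For every jointly invariant $\mu$, the entropy $h_\mu(S^iS'^j)$ is then a subadditive function of $(i,j)\in\Z^2$.

\subsection{Commuting automata}

For two commuting automata on the line, the action that they generate need not have an expansive half-space. Subadditivity holds nevertheless, because the flux of each automaton can be computed from two rows.

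\begin{thm}\label{Comm}
Let $F$ and $G$ be commuting cellular automata on $\Z$. If $\mu$ is invariant under $F$, $G$ and the shift, then
\[
h_\mu(F\circ G)\le h_\mu(F)+h_\mu(G).
\]
\end{thm}

\begin{proof}
In the space-time field of $F$, let $\cR_t$ and $\cL_t$ be generated by the $\w(x,t)$ with $x\ge0$ and $x\le0$, respectively. In each conditional entropy below, the condition determines all but finitely many of the sites involved. So these quantities are finite and obey the usual rules.

The integrals which define $s(\mp e_1)$ are sums over $a=0,1,2,\dots$. By stationarity and the chain rule,
\[
s(-e_1)=H\Big(\cR_0\,\Big|\bigvee_{t<0}\cR_t\Big)=\lim_{m\to\infty}\frac1m\,H(\cR_1\vee\dots\vee\cR_m\,|\,\cR_0).
\]
The same holds for $s(e_1)$, with $\cL$ in place of $\cR$. In particular, $\limsup_mH(\cR_m|\cR_0)/m\le s(-e_1)$.

For the converse, fix $m$ and let $\cR'_t$ be generated by the $\w(x,t)$ with $x\ge-\rho m$. Then $\cR'_{jm}$ determines $\cR_t$ for $jm\le t\le(j+1)m$. Hence
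\begin{align*}
H(\cR_1\vee\dots\vee\cR_{km}\,|\,\cR_0)
&\le H(\cR_0'\,|\,\cR_0)+\sum_{j=1}^{k-1}H(\cR'_{jm}\,|\,\cR'_{(j-1)m})\\
&\le\rho m\log|\Upsilon|+k\,H(\cR_m\,|\,\cR_0).
\end{align*}
Dividing by $km$ and letting $k\to\infty$ gives $s(-e_1)\le H(\cR_m|\cR_0)/m$. The argument for $s(e_1)$ is the same.

Let $\cR$ and $\cL$ be the $\sigma$-algebras of the two half-lines in $\Upsilon^\Z$. Since $h_\mu(F)=h(e_1)$, Corollary \ref{Seminorm} yields
\[
h_\mu(F)=\lim_{m\to\infty}\frac1m\Big(H_\mu(F^{-m}\cR\,|\,\cR)+H_\mu(F^{-m}\cL\,|\,\cL)\Big).
\]
This formula applies equally to $G$ and to $F\circ G$. Since $F$ and $G$ commute,
\[
H_\mu\big((F\circ G)^{-m}\cR\,\big|\,\cR\big)\le H_\mu(G^{-m}F^{-m}\cR\,|\,G^{-m}\cR)+H_\mu(G^{-m}\cR\,|\,\cR).
\]
By the $G$-invariance of $\mu$, the first term on the right equals $H_\mu(F^{-m}\cR\,|\,\cR)$. Adding the same inequality for $\cL$ completes the proof.
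\end{proof}

\subsection{Two examples}

{\bf Linear fields.}
This example shows that, up to scaling and approximation, convexity is the only restriction on directional entropy. Let $q$ be a prime, and let $f=\sum_vf_vX^v$ be a Laurent polynomial in $d$ variables over $\mathbb F_q$ whose largest exponent for $\prec$ is $0$. Let $N_f$ be its Newton polytope, the convex hull of its exponents. Let $P$ be Haar measure on the group of all $\w$ such that $\sum_vf_v\,\w(z+v)=0$ for every $z$.

By duality, the linear relations between the coordinates are exactly the multiples $uf$ of $f$. The variable $\w(0)$ is either a linear function of a given finite set of other coordinates, or else uniform and independent of them. If the largest exponent of $uf$ is $0$, then so is that of $u$, and $N_{uf}=N_u+N_f\supset N_f$. So for a convex set $B\ni0$ we have $g(B)=0$ if $N_f\subset B$, and $g(B)=\log q$ otherwise. Hence $P$ is predictable, and
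\[
E=(\log q)\,N_f .
\]

Suppose that all exponents other than $0$ have negative last coordinate. Then $P$ is generated by a recursion of finite order in time. Recording several consecutive rows in one turns it into a cellular automaton with the same $\cH$. Every compact convex set is a limit of rescaled lattice polytopes with a unique highest vertex. Therefore every seminorm on $\R^d$ is a limit of multiples of directional entropies of automata.

{\bf Surface-order growth is not sufficient.}
Predictability cannot be weakened to the condition $H(U_t)=O(t^n)$. Let $d=2$, and let $b,c$ be independent Haar-distributed $6$-adic integers. Write $u_j$ for the $j$th digit of a $6$-adic integer $u$. Give the site $(x,y)$ the label
\[
\big((x+b)_j\bmod2,\ (y+c)_j\bmod3\big)_{j\ge0}.
\]
Assign independent fair bits to the distinct labels, and let $\w(x,y)$ be the bit of the label of $(x,y)$. This field is stationary.

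The residues of $b$ and $c$ modulo $6^k$ divide $\Z^2$ into blocks of side $6^k$, on which the digits of order at least $k$ are constant. They also determine which sites of a block share a label. A block carries $6^k$ labels, each of its rows carries $2^k$, and each of its columns carries $3^k$.

A square of side $6^k$ therefore shows at most $36^k\,2^{4\cdot6^k}$ patterns, so that $H(U_t)=O(t)$. A horizontal or vertical strip of length $6^k$ and width $w$ shows at most $36^k\,2^{2w3^k}$ patterns. So the shifts by $e_1$ and by $e_2$ have entropy zero.

Along a diagonal, $u=x+b$ varies while $e=(y+c)-(x+b)$ is fixed. Once the digits of $u$ below $j$ are known, so is the carry into position $j$ in $u+e$. The $j$th entry of the label then gives $u_j$ modulo $2$ and modulo $3$. Thus the label determines $u$, and the bits along a diagonal are independent. The shift by $e_1+e_2$ has entropy at least $\log2$, and $h$ is not convex.

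\end{document}
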